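# The Halperin–Nelson–Young exponent of the two-dimensional dislocation gas

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study the hard-core gas of dislocations on which the Kosterlitz–Thouless–Halperin–Nelson–Young theory of two-dimensional melting is based. At small activity we construct the melting line and prove that the renormalised Young modulus equals $16\pi$ on it. On the solid side the modulus has a cusp with the predicted exponent $\nu=0.36963\ldots$. On the other side the finite-size modulus drops below $16\pi$ at a length whose logarithm diverges with the same exponent. We also obtain a universal relation between the two amplitudes and the logarithmic finite-size correction on the line.

**Keywords:** two-dimensional melting, dislocations, vector Coulomb gas, renormalisation group, critical exponents

**A.M.S. subject classification:** 82B28, 82B27, 82B21

# Table of contents

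1. Introduction
2. Polymer activities and their renormalisation
3. The flow for the dislocation gas
4. Solution near the melting line

Appendix A. Proof of Lemma 2.5

# 1 Introduction

Let $\mathbb L\subset\mathbb R^2$ be the triangular lattice with unit spacing, $\mathfrak B$ the set of its six unit vectors, $D_6$ its point group and $\mathbb L^*:=\{k: k\cdot\mathbb L\subset2\pi\mathbb Z\}$. Write $\mathbb T_R:=\mathbb R^2/R\mathbb L$ and let $R\in\mathbb D:=\{4,8,16,\dots\}$. A dislocation is a position $x\in\mathbb T_R$ together with a Burgers vector $b\in\mathfrak B$. In the plane, dislocations interact through the elastic kernel

$$G(x):=\frac1{4\pi}\Big(-\log|x|\,\mathbb 1+\frac{x\otimes x}{|x|^2}\Big).$$

Its Fourier transform at $q\ne0$ is $P(q)/|q|^2$, where $P(q):=q^\perp\otimes q^\perp/|q|^2$. The periodic version is

$$G_R(x):=\frac1{|\mathbb T_R|}\sum_{q\in R^{-1}\mathbb L^*\setminus\{0\}}e^{iq\cdot x}\frac{P(q)}{|q|^2}+c_R\mathbb 1,$$

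with $c_R$ fixed by $G_R(x)-G(x)\to0$ as $x\to0$.

We also allow a short-range core interaction. This is a bounded real function $v(b,b',x)$, vanishing for large $|x|$, such that

$$v(b,b',x)=v(b',b,-x)=v(-b,-b',x)=v(Ob,Ob',Ox),\qquad O\in D_6 .$$

An *edge* $e$ of a configuration is an unoriented straight segment of positive length on the torus whose end points are dislocations, possibly the same one. We write $v(e)$ for $v$ evaluated at the two Burgers vectors and the displacement along $e$. The *dislocation gas* is the probability measure with partition function

$$\sum_{n\ge0}\frac{z^n}{n!}\sum_{b_1+\dots+b_n=0}\ \int_{|x_i-x_j|\ge1/4}\exp\Big(-K\sum_{i<j}b_i\cdot G_R(x_i-x_j)b_j-\sum_ev(e)\Big)\mathrm dx_1\cdots\mathrm dx_n. \tag{1.1}$$

We denote its expectation by $\langle\cdot\rangle_R$. Here $z>0$ is the activity and $K$ is the Young modulus divided by the temperature. The core diameter $1/4$ is a choice of the unit of length. For $v=0$ this is the model of [HN78, NH79, You79].

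For a smooth divergence-free $h:\mathbb T_1\to\mathbb R^2$ put $\rho_R(h):=\sum_ib_i\cdot h(x_i/R)$. Let $k$ be a shortest non-zero vector of $\mathbb L^*$ and $h_*(x):=k^\perp\cos(k\cdot x)$. The *finite-size Young modulus* is

$$K_{\rm eff}(R):=K-K^2\,\frac{\langle\rho_R(h_*)^2\rangle_R}{\|\nabla h_*\|^2}, \tag{1.2}$$

where $\|\cdot\|$ is the $L^2$ norm. This is the linear response formula: weak external Burgers densities of wave vector $k/R$ interact through the screened kernel $K_{\rm eff}(R)P(q)/|q|^2$. We set

$$K_{\rm ren}:=\lim_{\mathbb D\ni R\to\infty}K_{\rm eff}(R),\qquad \xi_\delta:=\inf\{R\in\mathbb D:K_{\rm eff}(R)\le16\pi-\delta\},$$

the first whenever the limit exists. The length $\xi_\delta$ is the scale at which the modulus is seen to fall below the stability threshold $16\pi$ of the solid.

Halperin, Nelson and Young predicted that $K_{\rm ren}=16\pi$ at melting, and that the transition is governed by the exponent

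$$\nu:=\frac12\Big(1-\frac1D\Big)=0.36963\ldots,\qquad D:=\Big(1+\frac{24\,(2I_0-I_1)}{I_0^2}\Big)^{1/2}, \tag{1.3}$$

where $I_j:=I_j(2)$ are values of modified Bessel functions. Their derivation uses recursion relations truncated at second order in the activity. We prove these predictions for the measure (1.1).

## 1.1 Methodology and main results

A sine-Gordon transformation turns (1.1) into a perturbation of a divergence-free Gaussian vector field. We integrate this field scale by scale on a tiling by equilateral triangles, which retains the hexagonal symmetry. This gives a single holomorphic map on a Banach space. Its second-order part contains the Halperin–Nelson–Young recursion.

The critical orbit of the full map is obtained from a forward-backward system around the explicit solution of the truncated recursion. Nearby orbits are controlled by an almost conserved quantity, in which $\nu$ appears as a weight.

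**Theorem 1.1.** *(Melting line). There exist $z_0,c_*,\delta_0>0$, depending only on $v$, and a continuous function*

$$K_c(z)=16\pi+8\pi^2eI_0(1+D)\,z+O(z^2),\qquad 0<z\le z_0, \tag{1.4}$$

*such that the following holds for $|K-K_c(z)|\le c_*z$.*

1. *If $K\ge K_c(z)$, then $K_{\rm eff}(R)>16\pi$ for every $R\in\mathbb D$ and $K_{\rm ren}$ exists. It equals $16\pi$ if and only if $K=K_c(z)$. For every smooth divergence-free $h$, the variable $\rho_R(h)$ converges in law to a centred Gaussian with variance $(K-K_{\rm ren})K^{-2}\|\nabla h\|^2$.*
2. *If $K<K_c(z)$, then $\xi_\delta<\infty$ for every $\delta\in(0,\delta_0]$.*

Below, $\sim$ means that the ratio of the two sides tends to one.

**Theorem 1.2.** *(Critical behaviour). For every $z\in(0,z_0]$ there is $\mathfrak a=\mathfrak a(z,v)\in(0,\infty)$ such that, for every $\delta\in(0,\delta_0]$,*

$$K_{\rm ren}-16\pi\sim\mathfrak a\,(K-K_c)^{\nu}\qquad\text{as }K\downarrow K_c, \tag{1.5}$$

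$$\log\xi_\delta\sim\frac{8\pi^2}{\mathfrak a\sin(\pi\nu)}\,(K_c-K)^{-\nu}\qquad\text{as }K\uparrow K_c. \tag{1.6}$$

*At $K=K_c$,*

$$K_{\rm eff}(R)-16\pi\sim\frac{8\pi(1-\nu)}{\nu\log R}\qquad\text{as }R\to\infty. \tag{1.7}$$

**Remark 1.3.** The exponent, the constant in (1.7) and the product of the amplitudes in (1.5) and (1.6) depend neither on $z$ nor on $v$.

**Remark 1.4.** For $K<K_c$ we control the gas up to the scale $\xi_{\delta_0}$. We do not prove that $K_{\rm ren}=0$ there, nor that $\xi_\delta$ is comparable to a screening length in infinite volume. Those statements concern the flow at strong coupling.

## 1.2 Comparison with the literature

**Dislocation-mediated melting.** The mechanism and the threshold $16\pi$ go back to Kosterlitz and Thouless [KT73]. The recursion relations and the value of $\nu$ are due to Halperin and Nelson [HN78, NH79] and Young [You79]. See [ZR19] for a physical derivation through a sine-Gordon duality. The exponent differs from the value $1/2$ for vortices because two elementary Burgers vectors can add up to a third. Its precise value also depends on the angular part of $G$. The analogue of (1.7) for vortices was predicted in [WM88].

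Rigorous results on dislocations at positive temperature include [BCH+18, GT19], which prove order at low temperature in three dimensions. To our knowledge, neither the planar melting line nor the exponent (1.3) had been established.

**Scalar charges.** The low-temperature phase of the planar Coulomb gas was constructed by Fröhlich and Spencer [FS81] and analysed with the renormalisation group by Dimock and Hurd [DH00]. The closest earlier work is that of Falco [Fal12, Fal13], who constructed the Kosterlitz–Thouless line at small activity and computed correlation exponents along it. See also [BPR24] for the Discrete Gaussian model. For the XY model, the critical exponent $1/4$ and the essential singularity of the correlation length are the subject of the recent preprints [Ope26a, Ope26b]. All these works concern scalar charges.

**The renormalisation method.** Polymer activities with large-field regulators come from [BY90], and we use finite-range covariances as in [Bry09]. Assigning a small polymer to a single block follows [ABKM19]. The decomposition into charge sectors and the imaginary shift in Appendix A are taken from [DH00, Fal12]. The estimates in these references do not cover our vector field, so we prove the ones we need.

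Two further points require care here. There are three marginal gradient terms, and we must show that they do not drift once the dislocations are bound. Moreover, the exponent requires a sharp comparison of nearby orbits over a diverging number of scales.

**Structure of the paper.** Section 2 constructs the renormalisation map. Section 3 relates it to (1.1), identifies its Gaussian fixed points and computes its second-order part. Section 4 analyses the orbits and proves both theorems. An estimate on the linearised map is postponed to Appendix A.

Throughout, $\beta:=16\pi$. Constants $C,c$ and those implicit in $O(\cdot)$ and $\lesssim$ may depend on $v$ and on the auxiliary choices of Section 2, but not on $z$, $K$, $R$ or the scale.

# 2 Polymer activities and their renormalisation

In this section we define one step of the renormalisation group and describe its linearisation.

## 2.1 Scale decomposition

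Let $\eta$ be a real, radial, smooth function supported in $\{|x|\le1/8\}$, normalised so that $\int_0^\infty|\ell q|^4\hat\eta(\ell q)^2\,\mathrm d\ell/\ell=1$ for $q\ne0$. Define

$$\hat g(q):=q^\perp\otimes q^\perp\,\hat\eta(q)^2,\qquad \chi(q):=1-\int_0^1|\ell q|^4\hat\eta(\ell q)^2\frac{\mathrm d\ell}\ell,\qquad \Gamma_{a,a'}(x):=\beta\int_a^{a'}g(x/\ell)\frac{\mathrm d\ell}\ell .$$

The kernel $g$ is smooth and supported in $\{|x|\le1/4\}$, and $g(0)=\mathbb 1/4\pi$. The function $\chi$ is Schwartz, with $0\le\chi\le1$ and $1-\chi(q)=O(|q|^4)$. By the Paley–Wiener theorem, its inverse Fourier transform $\check\chi$ is supported in $\{|x|\le1/4\}$. Moreover

$$\hat\Gamma_{a,a'}(q)=\beta\big(\chi(aq)-\chi(a'q)\big)\frac{P(q)}{|q|^2},\qquad \Gamma_{1,\ell}(0)=4\log\ell\;\mathbb 1 .$$

Put $\gamma:=\Gamma_{0,1}$. Away from the origin, the Fourier transform of $\gamma-\beta G$ is $-\beta\chi P/|q|^2$. Hence $\gamma-\beta G$ is smooth, and by symmetry

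$$\gamma(x)=4\Big((c_0-\log|x|)\mathbb 1+\frac{x\otimes x}{|x|^2}\Big)+O(|x|^2) \tag{2.1}$$

for some $c_0\in\mathbb R$.

On a torus, these kernels are defined by their Fourier series over $q\ne0$. For $a>0$ they are covariances of smooth divergence-free Gaussian fields. We denote by $\Phi$ the sum of a field with covariance $\Gamma_{1,\infty}$ and an independent uniform constant in $\mathbb R^2/\mathbb L^*$.

We use the norm $\|f\|_{C^2}:=\max_{j\le2}\sup|\nabla^jf|$ and fix

$$\mathfrak h:=4\sup_{\ell\ge1,\ |\mathsf e|=1}\big\|(\Gamma_{1,\ell}-\Gamma_{1,\ell}(0))\mathsf e\big\|_{C^2(\{|x|\le1\})}<\infty. \tag{2.2}$$

## 2.2 Spaces of activities

A *block* is a closed unit triangle with vertices in $\mathbb L$. A *polymer* $X$ is a union of blocks in one of the tori $\mathbb T_M$, $M\in\mathbb D$, and $|X|$ is its number of blocks. Distinct connected components of $X$ are at distance at least $\sqrt3/2$. We write $X^+$ and $X^*$ for the open $1/8$- and $3/8$-neighbourhoods of $X$.

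A *field* is a smooth map $\mathbb T_M\to\mathbb C^2/\mathbb L^*$. It may wind around the torus, but its derivatives and its imaginary part are well defined.

Fix a smooth non-increasing function $\varrho$ equal to $1$ on $[0,1/4]$ and to $0$ on $[3/8,\infty)$. For real fields set

$$\mathcal R_X(\varphi):=\int\varrho_X\sum_{j=1}^4|\nabla^j\varphi|^2,\qquad \varrho_X:=\varrho(\operatorname{dist}(\cdot,X)).$$

This quantity is increasing in $X$ and additive over components.

**Definition 2.1.** *(Activity). An activity $F$ assigns to each connected polymer $X$, in each $\mathbb T_M$, a function $F(X,\varphi)$ of the fields with $\|\operatorname{Im}\varphi\|_{C^2(X^+)}<\mathfrak h$, such that:*

1. *$F(X,\cdot)$ is even, depends only on $\varphi|_{X^+}$, and is holomorphic along finite-dimensional complex affine subspaces.*
2. *If $\iota:X^*\to Y^*$ is a bijective local isometry with linear part $O\in D_6$ which maps the blocks of $X$ onto those of $Y$, then $F(Y,\varphi')=F(X,\varphi)$ whenever $\varphi'\circ\iota=O\varphi$ on $X^+$. The two polymers may lie in different tori.*

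*We extend $F$ multiplicatively over components, with $F(\emptyset)=1$, and put $Z_F(\varphi):=\sum_{X\subset\mathbb T_M}F(X,\varphi)$. For $\kappa>0$ and $\Lambda\ge1$ define*

$$\|F(X)\|_X:=\sup_{\varphi\text{ real},\ \|f\|_{C^2(X^+)}<\mathfrak h}e^{-\kappa\mathcal R_X(\varphi)}|F(X,\varphi+f)|,\qquad \|F\|_\Lambda:=\sup_{X\text{ connected}}\Lambda^{|X|}\|F(X)\|_X,$$

*where $f$ is smooth and $\mathbb C^2$-valued. Let $\mathcal B$ be the Banach space of activities with $\|F\|_\Lambda<\infty$ and $F(B,0)=0$ for blocks $B$.*

If $X$ has $n$ components, then $\|F(X)\|_X\le\|F\|_\Lambda^n\Lambda^{-|X|}$. We call $F$ real if it is real on real fields. All constructions below preserve reality. Since evaluations determine the norm, a bounded map into $\mathcal B$ is holomorphic as soon as all its evaluations are.

We now fix the constants. Let $c_1$ bound the number of blocks that meet a set of diameter at most one. Put $n_0:=4c_1$, let $L\ge8(n_0+1)$ be a power of two, and set

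$$\lambda:=\log L,\qquad c_2:=3^{13L^2},\qquad \Lambda:=4c_2 .$$

The constant $\kappa$ is fixed by the next lemma.

**Lemma 2.2.** *For $\kappa>0$ small enough the following bounds hold.*

1. *Let $X\subset\mathbb T_{LM}$ and $Y\subset\mathbb T_M$ satisfy $X^*\subset LY^+$, and let $\zeta$ have covariance $\Gamma_{1,L}$. For real $\psi$,*
$$\mathbb E\,e^{\kappa\mathcal R_X(\psi(\cdot/L)+\zeta)}\le2^{|X|}e^{\kappa\mathcal R_Y(\psi)} .$$
2. *If $B$ is a block and $\zeta$ has covariance $\Gamma_{1,\ell}$ on $\mathbb T_{\ell M}$, where $\ell=L^n$, then $\mathbb E\,e^{2\kappa\mathcal R_B(\zeta)}\le2$.*
3. *$\mathbb E\,e^{2\kappa\mathcal R_{\mathbb T_M}(\Phi)}<\infty$ for $M<4L$.*

**Proof.** Put $\varphi=\psi(\cdot/L)$. Integration by parts gives

$$2\int\varrho_X\nabla\varphi:\nabla\zeta=-2\int\zeta\cdot\big(\varrho_X\Delta\varphi+(\nabla\varrho_X\cdot\nabla)\varphi\big).$$

Since $1-\varrho$ is smooth and non-negative, $|\nabla\varrho_X|^2\le C(1-\varrho_X)$. The right-hand side is therefore at most $\int_{X^*}\big((1-\varrho_X)|\nabla\varphi|^2+|\nabla^2\varphi|^2+C|\zeta|^2\big)$. Consequently

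$$\mathcal R_X(\varphi+\zeta)\le\int_{X^*}\Big(|\nabla\varphi|^2+3\sum_{j=2}^4|\nabla^j\varphi|^2\Big)+C\|\zeta\|_{H^4(X^*)}^2 .$$

Rescaling multiplies the term with $j$ derivatives by $L^{2-2j}$, and $\varrho_Y=1$ on $X^*/L$. So the integral is at most $\mathcal R_Y(\psi)$.

The covariance of $\zeta$ in $H^4(X^*)$ has operator norm at most $C$ and trace at most $C|X|$. The Gaussian determinant formula gives the first bound for small $\kappa$.

The other two bounds follow from $\mathbb E e^{t\mathcal R}\le(1-2t\,\mathbb E\mathcal R)^{-1/2}$, which holds for non-negative Gaussian quadratic forms when $0\le 2t\,\mathbb E\mathcal R<1$. Here $\mathbb E\mathcal R_B(\zeta)$ is bounded uniformly in $\ell$, because only derivatives of $\zeta$ occur. □

## 2.3 The renormalisation map

With a connected $X\subset\mathbb T_{LM}$ we associate a random connected polymer $\pi(X)\subset\mathbb T_M$.

- If $|X|<n_0$, choose a block $B\subset X$ uniformly and let $\pi(X)$ be the block $B'$ with $B\subset LB'$.
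- Otherwise, let $\pi(X)$ be the smallest polymer with $X\subset L\pi(X)$.

In both cases $X^*\subset L\pi(X)^+$. For general $X$, let $\pi(X)$ be the union of the images of its components, chosen independently.

A connected $X$ with $|X|\ge2$ satisfies $|\pi(X)|\le|X|/2$. This is clear if $|X|<n_0$. Otherwise, a walk around a spanning tree covers $X$ by at most $2|X|/L+1$ sets of diameter at most $L$, so that $|\pi(X)|\le c_1(2|X|/L+1)\le|X|/2$. Hence a polymer with $n$ components satisfies

$$|X|\ge2|\pi(X)|-n. \tag{2.3}$$

With $\zeta$ of covariance $\Gamma_{1,L}$, define

$$F^\sharp(Y,\psi):=\sum_X\mathbb P(\pi(X)=Y)\,\mathbb E\,F(X,\psi(\cdot/L)+\zeta).$$

To remove constants, for an activity $F$ with $\mathsf c:=F(B,0)$ define

$$(\mathcal NF)(Y):=(1+\mathsf c)^{-|Y|}\sum_{X\subset Y}(-\mathsf c)^{|Y|-|X|}F(X).$$

The *renormalisation map* is $\mathcal TF:=\mathcal N(F^\sharp)$. Below, $\propto$ means equality up to a non-zero factor independent of the field.

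**Proposition 2.3.** *If $\|F\|_{4\Lambda}\le1$, then $\mathcal NF\in\mathcal B$, $\|\mathcal NF\|_\Lambda\le1$ and $Z_{\mathcal NF}\propto Z_F$. The map $\mathcal T:\{F\in\mathcal B:\|F\|_\Lambda<1/\Lambda\}\to\mathcal B$ is holomorphic, $\mathcal T0=0$, and*

$$\mathbb E\,Z_F(\psi(\cdot/L)+\zeta)\propto Z_{\mathcal TF}(\psi). \tag{2.4}$$

**Proof.** The formula for $\mathcal NF$ factorises over components and gives $(\mathcal NF)(B,0)=0$. The binomial theorem gives $Z_{\mathcal NF}=(1+\mathsf c)^{-2M^2}Z_F$ on $\mathbb T_M$. Since $|\mathsf c|\le(4\Lambda)^{-1}$, each of the $2^{|Y|}$ terms in $(\mathcal NF)(Y)$ has norm at most $2^{|Y|}(4\Lambda)^{-|Y|}$. This proves the first statement.

Suppose $\pi(X)=Y$. Each component of $X$ is mapped into a single component $Y_i$ of $Y$. The sets $LY_i^+$ are more than $L/4$ apart, so the restrictions of $\zeta$ to them are independent. Thus $F^\sharp$ factorises over components.

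An isometry as in Definition 2.1 preserves displacements of length at most $1/4$ between points of $Y^+$. After scaling by $L$, it therefore preserves the law of $\zeta$ on $LY^+$, as well as the law of $\pi$. Hence $F^\sharp$ is an activity.

All $X$ contributing to $F^\sharp(Y)$ lie in a fixed set of at most $13L^2|Y|$ blocks, so $\sum_X2^{|X|}\le c_2^{|Y|}$. By Lemma 2.2 and (2.3),

$$\|F^\sharp(Y)\|_Y\le c_2^{|Y|}\Lambda^{-2|Y|}\sup_{n\ge1}(\Lambda\|F\|_\Lambda)^n\le(4\Lambda)^{-|Y|}. \tag{2.5}$$

Thus $\mathcal T$ is bounded, and its evaluations are holomorphic. Finally, summing the definition of $F^\sharp$ over $Y$ gives (2.4). □

Let $\mathcal Q$ be the space of quadratic forms on $2\times2$ matrices given by

$$Q(A)=\tfrac12\sigma|A|^2+\sigma'(\operatorname{tr}A)^2+\sigma''\operatorname{tr}(A^2),$$

and write $\sigma=\sigma(Q)$. These are all the quadratic forms invariant under conjugation by $D_6$, since the matrices split into three inequivalent absolutely irreducible representations. If $\varphi$ is divergence-free and does not wind, integration by parts gives

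$$\int_{\mathbb T_M}Q(\nabla\varphi)=\tfrac12\sigma(Q)\|\nabla\varphi\|^2. \tag{2.6}$$

With $W(\varphi):=\sum_{b\in\mathfrak B}e^{ib\cdot\varphi}$, define $\mathcal V(Q,y)\in\mathcal B$ by

$$\mathcal V(Q,y)(B,\varphi):=\int_B\big(-Q(\nabla\varphi)+y(W(\varphi)-6)\big)$$

on blocks, and by zero on larger connected polymers. These activities form a four-dimensional subspace $\mathcal E$. Let $\mathcal L:=\mathrm D\mathcal T(0)$.

**Proposition 2.4.** *There is a closed $\mathcal L$-invariant subspace $\mathcal S$ with $\mathcal B=\mathcal E\oplus\mathcal S$. We have $\mathcal L|_{\mathcal E}=\mathrm{Id}$ and, in an equivalent norm, $\|\mathcal L|_{\mathcal S}\|\le1/2$.*

Let $\mathcal B_1\subset\mathcal B$ consist of the activities that vanish on connected polymers with more than one block. This subspace is $\mathcal L$-invariant. For $F\in\mathcal B_1$, $\ell=L^n$ and $\zeta$ of covariance $\Gamma_{1,\ell}$,

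$$(\mathcal L^nF)(B',\psi)=\sum_{B\subset\ell B'}\mathbb E\big[F(B,\psi(\cdot/\ell)+\zeta)-F(B,\zeta)\big]. \tag{2.7}$$

The proof of Proposition 2.4 uses the following lemma, which is proved in Appendix A.

**Lemma 2.5.** *For $F\in\mathcal B_1$ and $n\ge0$ we have $\operatorname{dist}(\mathcal L^nF,\mathcal E)\le CL^{-n}\|F\|_\Lambda$.*

**Proof of Proposition 2.4.** Formula (2.7) and the identity $\mathbb Ee^{ib\cdot\zeta(x)}=\ell^{-2}$, $b\in\mathfrak B$, show that $\mathcal L$ is the identity on $\mathcal E$. By Lemma 2.5, its spectral radius on $\mathcal B_1/\mathcal E$ is at most $1/L$.

If $|Y|\ge2$, only connected $X$ with $|X|\ge2|Y|$ contribute to $(\mathcal LF)(Y)$. As in (2.5), the norm of $\mathcal L$ on $\mathcal B/\mathcal B_1$ is then at most $c_2/\Lambda=1/4$.

The spectral radius on $\mathcal B/\mathcal E$ is thus at most $1/4$. We take for $\mathcal S$ the spectral subspace of $\mathcal L$ associated with this part of the spectrum. □

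# 3 The flow for the dislocation gas

We now represent (1.1) by a small activity and bring $\mathcal T$ into a normal form.

## 3.1 Initial condition and observables

Put $s:=1/K-1/\beta$, so that $K=\beta/(1+\beta s)$, and let $|s|$ be small. Weighting the law of $\Phi$ by $e^{-s\|\nabla\Phi\|^2/2}$ changes its Gaussian covariance to $C_s$, where $\hat C_s=\beta\chi(1+\beta s\chi)^{-1}P/|q|^2$. From the identity

$$K-\frac{\beta\chi}{1+\beta s\chi}=\frac{K(1-\chi)}{1+\beta s\chi}$$

we obtain, with all kernels periodised,

$$KG_R=C_s+\frac K\beta\gamma+w_s+Kc_R\mathbb 1,\qquad w_s:=\frac K\beta\sum_{j\ge1}(-\beta s)^j\,\gamma*\check\chi^{*j}. \tag{3.1}$$

The kernel $\gamma*\check\chi^{*j}$ is bounded uniformly in $j$ and supported in $\{|x|\le(j+1)/4\}$. In the plane, therefore,

$$|w_s(x)|\le C(\beta|s|)^{\max(1,\,4|x|-1)}. \tag{3.2}$$

The term $\gamma$ vanishes outside the hard core. The constant $c_R$ is read off by letting $x\to0$ in (3.1) and using (2.1); all matrices at $x=0$ are scalar by symmetry. Neutrality gives $\sum_{i<j}b_i\cdot b_j=-n/2$. Hence the elastic energy in (1.1) equals

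$$\frac12\sum_{i,j}b_i\cdot C_s(x_i-x_j)b_j+\sum_ew_s(e)+n\Big(\frac{2c_0K}\beta+\frac{w_s(0)_{11}}2\Big).$$

Here $w_s$ is the planar kernel, and $w_s(e):=b\cdot w_s(x)b'$ for an edge with data $(b,b',x)$. Define

$$y:=z\exp\Big(-\frac{2c_0K}\beta-\frac{w_s(0)_{11}}2\Big)=ze^{-2c_0}(1+O(s)),\qquad f_e:=e^{-w_s(e)-v(e)}-1, \tag{3.3}$$

$$\Xi(\varphi):=\sum_{n\ge0}\frac{y^n}{n!}\sum_{b_1,\dots,b_n}\int_{|x_i-x_j|\ge1/4}e^{i\sum_jb_j\cdot\varphi(x_j)}\prod_e(1+f_e)\,\mathrm dx_1\cdots\mathrm dx_n .$$

The uniform constant in $\Phi$ enforces neutrality, so

$$\langle e^{i\rho_R(h)}\rangle_R=\frac{\mathbb E\big[e^{-s\|\nabla\Phi\|^2/2}\,\Xi(\Phi+h(\cdot/R))\big]}{\mathbb E\big[e^{-s\|\nabla\Phi\|^2/2}\,\Xi(\Phi)\big]}. \tag{3.4}$$

**Proposition 3.1.** *There is a holomorphic map $(Q,y)\mapsto F^{\rm in}(Q,y)\in\mathcal B$, defined near zero, such that on every torus and with $s=\sigma(Q)$,*

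$$Z_{F^{\rm in}(Q,y)}(\varphi)\propto e^{-\int Q(\nabla\varphi)}\,\Xi(\varphi),\qquad F^{\rm in}(Q,y)=\mathcal V(Q,y)+O(|Q|^2+|y|^2).$$

**Proof.** Expand $\prod_B\big(1+(e^{-\int_BQ(\nabla\varphi)}-1)\big)$ and $\prod_e(1+f_e)$. A term consists of a set of selected blocks, a configuration of dislocations and a finite set of edges. Its *support* is the union of the selected blocks and of the blocks that meet a dislocation or a selected edge. Let $F(X)$ be the sum of the terms with support $X$.

The hard-core condition does not couple different components of $X$, and every selected edge lies in one component. Thus $F$ factorises. It has the symmetries of Definition 2.1, and $Z_F=e^{-\int Q}\Xi$.

For real $\varphi$, $\|f\|_{C^2}<\mathfrak h$ and small $Q$,

$$\big|e^{-\int_BQ(\nabla\varphi+\nabla f)}-1\big|\le C|Q|\,e^{\kappa\int_B|\nabla\varphi|^2}.$$

An edge of length $|e|$ meets $n_e\le C(1+|e|)$ blocks. Apply the hard-core packing bound to the periodic lift of a configuration of $n$ dislocations. By (3.2), for small $s$ this gives $\sum_e|f_e|(8\Lambda)^{n_e}\le Cn$.

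Now distribute the factor $(8\Lambda)^{|X|}$ among the blocks, dislocations and edges of each term. We obtain

$$(8\Lambda)^{|X|}\|F(X)\|_X\le(1+C|Q|)^{|X|}e^{C|y||X|}\le2^{|X|}$$

for small complex $(Q,y)$. So $\|F\|_{4\Lambda}\le1$, and we put $F^{\rm in}:=\mathcal NF$. The only terms of first order consist of one selected block or of one dislocation without edges. They give $\mathcal V(Q,y)$. □

**Remark 3.2.** By (2.6), all $Q$ with the same $\sigma(Q)$ represent the same gas. We use the two free parameters in Section 4.1.

Write $R=L^NM$ with $4\le M<4L$. For small $F\in\mathcal B$ and $h$ on $\mathbb T_1$, define

$$\mathcal Z^M_F(h):=\frac{\mathbb E\,Z_F(\Phi+h(\cdot/M))}{\mathbb E\,Z_F(\Phi)},\qquad \Sigma_M(F):=-\frac{\partial_t^2\log\mathcal Z_F^M(th_*)|_{t=0}}{\|\nabla h_*\|^2},$$

where the fields live on $\mathbb T_M$. By Lemma 2.2, these functions are holomorphic in $F$ near zero. Also, $\mathcal Z_F^M(h)$ is jointly continuous in $F$ and in real $h\in C^\infty$. The average of $W$ over the constant mode vanishes, so

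$$\mathrm D\Sigma_M(0)\,\mathcal V(Q,y)=\sigma(Q). \tag{3.5}$$

**Lemma 3.3.** *Let $Q$ be real with $\sigma(Q)=s$, let $y$ be given by (3.3), and suppose that $F_j:=\mathcal T^jF^{\rm in}(Q,y)$ is small for $j\le N$. With $h':=(1+\beta s\chi(i\nabla/R))h$,*

$$\langle e^{i\rho_R(h)}\rangle_R=e^{\frac s2\int\nabla h:\nabla h'}\,\mathcal Z^M_{F_N}(h'), \tag{3.6}$$

$$K_{\rm eff}(R)=\beta-\beta^2\Sigma_M(F_N)+O\big(|s|R^{-4}(|s|+|\Sigma_M(F_N)|)\big). \tag{3.7}$$

**Proof.** The field $\Phi$ on $\mathbb T_R$ is the sum of a field with covariance $\Gamma_{1,L^N}$ and an independent dilated copy of $\Phi$ on $\mathbb T_M$. By (2.4) and (2.6),

$$\mathcal Z^M_{F_N}(h')\propto\mathbb E\big[e^{-s\|\nabla(\Phi+h'(\cdot/R))\|^2/2}\,\Xi(\Phi+h'(\cdot/R))\big].$$

Complete the square with respect to the covariance $C_s$. This shifts $\Phi$ by $(h-h')(\cdot/R)$ and produces the factor $e^{-\frac s2\int\nabla h:\nabla h'}$. Comparison with (3.4) gives (3.6).

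For $h=th_*$ we have $h'=\vartheta h$ with $\vartheta=\beta/K+O(|s|R^{-4})$. Differentiating (3.6) twice in $t$ gives

$$K_{\rm eff}(R)=K+K^2s\vartheta-K^2\vartheta^2\Sigma_M(F_N).$$

Since $K\beta s=\beta-K$, this is (3.7). □

## 3.2 Gaussian fixed points

The next result shows that, without dislocations, the three gradient couplings do not drift at any order.

**Proposition 3.4.** *For small $Q\in\mathcal Q$, the limit $F_*(Q):=\lim_N\mathcal T^NF^{\rm in}(Q,0)$ exists and is a fixed point of $\mathcal T$. It is holomorphic in $Q$, and $F_*(Q)=\mathcal V(Q,0)+O(|Q|^2)$. For real $Q$ with $\sigma=\sigma(Q)$ and divergence-free $h$,*

$$\mathcal Z^M_{F_*(Q)}(h)=\exp\Big(-\frac{\sigma\|\nabla h\|^2}{2(1+\beta\sigma)}\Big). \tag{3.8}$$

**Proof.** Let $\mathcal B^0\subset\mathcal B$ be the closed subspace of activities invariant under the addition of real constants to the field. It contains $F^{\rm in}(Q,0)$. It is preserved by $\mathcal T$, and hence by the projection $\lim_n\mathcal L^n$ onto $\mathcal E$. So $\mathcal B^0=\mathcal V(\mathcal Q,0)\oplus(\mathcal S\cap\mathcal B^0)$. Denote the second component by $r$.

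The matrices $A$ with $A\mathbb L\subset\mathbb L^*$ form a lattice of full rank. We can therefore choose three of them, $A_1,A_2,A_3$, whose values determine an element of $\mathcal Q$. Each map $x\mapsto A_ix$ is a field on $\mathbb T_4$. For small $F\in\mathcal B^0$ define $\Psi(F)\in\mathcal Q$ by

$$\Psi(F)(A_i):=-\frac{\log Z_F(A_i\,\cdot)-\log Z_F(0)}{\operatorname{area}(\mathbb T_4)} .$$

Then $\mathrm D\Psi(0)\mathcal V(Q,0)=Q$, so $(\Psi,r)$ are holomorphic coordinates on $\mathcal B^0$ near zero.

Let $F_N=\mathcal T^NF^{\rm in}(Q,0)$. Since $\int\nabla\zeta=0$, formula (2.4) gives

$$Z_{F_N}(A_i\,\cdot)=e^{-\operatorname{area}(\mathbb T_4)Q(A_i)}Z_{F_N}(0).$$

Thus $\Psi(F_N)=Q$ as long as the orbit stays small. With $\Psi$ held fixed, the recursion for $r$ is $r\mapsto\mathcal Lr+O(|Q|^2+\|r\|^2)$. This is a contraction of a ball of radius $C|Q|^2$ containing $r_0$. By induction the orbit stays small, and it converges uniformly in $Q$. This proves the first assertions.

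Formula (3.8) follows from (3.6) with $y=0$ on letting $N\to\infty$. □

**Corollary 3.5.** *In the setting of Lemma 3.3, suppose that $F_N\to F_*(Q_\infty)$. Then $K_{\rm ren}=\beta/(1+\beta\sigma(Q_\infty))$, and $\rho_R(h)$ has the Gaussian limit stated in Theorem 1.1.*

**Proof.** Write $\sigma=\sigma(Q_\infty)$. By (3.8), $\Sigma_M(F_N)\to\sigma/(1+\beta\sigma)$ for each of the finitely many values of $M$. The first claim follows from (3.7). In (3.6) we have $h'\to(\beta/K)h$ in $C^\infty$. The limit is therefore Gaussian, with variance $\|\nabla h\|^2$ times

$$-\frac{s\beta}K+\frac{\beta^2\sigma}{K^2(1+\beta\sigma)}=\frac{K-K_{\rm ren}}{K^2}.\qquad\square$$

## 3.3 The flow to second order

**Proposition 3.6.** *(Normal form). Near $0\in\mathcal B$ there are holomorphic coordinates $u=(U,V,p,r)\in\mathbb C\times\mathbb C\times\mathbb C^2\times\mathcal S$, compatible with the real structure, in which $\mathcal T$ reads, with $S:=U+V$,*

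$$\begin{aligned}U_+&=U+(1-\nu)SU+E_U(u),&\qquad p_+&=p+E_p(u),\\ V_+&=V-\nu SV+E_V(u),&r_+&=\mathcal Lr+E_r(u).\end{aligned} \tag{3.9}$$

*The remainder satisfies*

$$|E(u)|\lesssim|u|^2|S|+|u|\|r\|,\qquad \|\partial_{(U,V,p)}E\|\lesssim|u|^2+\|r\|,\qquad\|\partial_rE\|\lesssim|u|. \tag{3.10}$$

*There is a linear isomorphism $(Q,y)\mapsto(U,V,p)$, with*

$$S=2\pi eI_0\lambda D\,e^{2c_0}y,\qquad 2\lambda\beta\sigma(Q)=\nu U-(1-\nu)V, \tag{3.11}$$

*such that the point $(Q,y,r)$ is the activity $\mathcal V(Q,y)+r+O(|u|^2)$, and the point $(Q,0,0)$ is $F_*(Q)$.*

**Proof.** *Step 1: structure of the map.* Write $F=F_*(Q)+\mathcal V(0,y)+r$ and $\mu=(Q,y)$. In these coordinates $\mathcal T$ fixes every point with $y=0$ and $r=0$. Its nonlinear part is therefore

$$y\,\big(l_{\mathcal E}(\mu),l_{\mathcal S}(\mu)\big)+O\big(|u|^2|y|+|u|\|r\|\big)$$

for some linear maps $l_{\mathcal E},l_{\mathcal S}$. Replacing $r$ by $r-y(1-\mathcal L)^{-1}l_{\mathcal S}(\mu)$ removes $l_{\mathcal S}$. We obtain

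$$\mu_+=\mu+\mathfrak b(\mu)+E_\mu,\qquad r_+=\mathcal Lr+E_r,$$

where $\mathfrak b$ is homogeneous quadratic and $|E|\lesssim|u|^2|y|+|u|\|r\|$. The derivative bounds in (3.10) follow from holomorphy.

*Step 2: a formula for $\mathfrak b$.* Start the flow from the activity $X\mapsto\prod_{B\subset X}(e^{\mathcal V(\mu)(B)}-1)$. It is holomorphic in $\mu$ and equals $\mathcal V(\mu)+O(|\mu|^2)$. After $N$ steps, the Taylor terms in $\mu$ of orders one and two are $(\mu,0)$ and $(N\mathfrak b(\mu),0)+O(1)$, respectively.

Fix a real field $\psi$ on $\mathbb T_4$, and expand $\log Z_F(\psi)-\log Z_F(0)$ to second order along this orbit. By (2.4), for real $\mu$,

$$\sum_{B\subset\mathbb T_4}\mathcal V(\mathfrak b(\mu))(B,\psi)=\lim_{N\to\infty}\frac{\operatorname{Var}\mathcal X(\psi)-\operatorname{Var}\mathcal X(0)}{2N}. \tag{3.12}$$

Here $\varepsilon=L^{-N}$, the field $\zeta$ has covariance $\gamma_\varepsilon:=\Gamma_{\varepsilon,1}$, and

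$$\mathcal X(\psi):=-\sigma\int\nabla\psi:\nabla\zeta-\frac\sigma2\int|\nabla\zeta|^2+y\varepsilon^{-2}\int W(\psi+\zeta).$$

The terms with $\sigma'$ and $\sigma''$ are deterministic because $\operatorname{div}\zeta=0$, and have been dropped. The left-hand side of (3.12) determines $\mathfrak b(\mu)$, as one sees by taking first constant and then affine $\psi$.

*Step 3: the logarithmic divergences.* We compute $\frac12\operatorname{Var}\mathcal X(\psi)$ up to terms that are bounded in $\varepsilon$ or independent of $\psi$.

The first term of $\mathcal X$ contributes only bounded quantities, because $\gamma_\varepsilon*\Delta\psi$ is bounded. The variance of the second term does not depend on $\psi$. For $b\in\mathfrak B$, Plancherel's formula gives $\|\nabla\gamma_\varepsilon b\|^2=\frac{\beta^2}{4\pi}\log\frac1\varepsilon+O(1)$. So the covariance of the second and third terms is

$$\frac{\sigma y}2\sum_b\|\nabla\gamma_\varepsilon b\|^2\int e^{ib\cdot\psi}=2\beta\sigma y\,\log\frac1\varepsilon\int W(\psi)+O(1).$$

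Half the variance of the third term is

$$\frac{y^2}2\sum_{b,b'}\iint e^{ib\cdot\psi(x)+ib'\cdot\psi(x+d)}\big(e^{-b\cdot\gamma_\varepsilon(d)b'}-1\big)\,\mathrm dx\,\mathrm dd .$$

For $|d|\ge\varepsilon$ we have $\gamma_\varepsilon(d)=\gamma(d)$, and (2.1) applies. For $|d|<\varepsilon$ we have $\gamma_\varepsilon(d)=4\log\frac1\varepsilon\,\mathbb 1+O(1)$. This region contributes $O(1)$ after the value at $\psi=0$ is subtracted. Pairs with $b\cdot b'>0$ also contribute $O(1)$. Two cases remain. Write $\mathsf n=d/|d|$.

If $b'=-b$, the kernel is $e^{4c_0}|d|^{-4}e^{4(b\cdot\mathsf n)^2}(1+O(|d|^2))$. After symmetrising in $b$ and subtracting the value at $\psi=0$, it multiplies $-\frac12(b\cdot\nabla\psi\,d)^2+O(|d|^3)$. The contribution is $-e^{4c_0}y^2\log\frac1\varepsilon\int Q_*(\nabla\psi)$, where

$$Q_*(A):=\frac14\sum_{b\in\mathfrak B}\int_{S^1}(b\cdot A\mathsf n)^2e^{4(b\cdot\mathsf n)^2}\mathrm d\mathsf n .$$

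To find $\sigma(Q_*)$, take $A=\mathsf e^\perp\otimes\mathsf e$ with $|\mathsf e|=1$, for which $Q_*(A)=\sigma(Q_*)/2$. The average of $\sin^2\alpha\cos^2(\alpha+\theta)$ over six equally spaced angles $\alpha$ is $\frac14(1-\frac12\cos2\theta)$. Hence

$$\sigma(Q_*)=\frac34\int_0^{2\pi}\Big(1-\frac{\cos2\theta}2\Big)e^{2+2\cos2\theta}\mathrm d\theta=\frac{3\pi e^2}4(2I_0-I_1).$$

If $b\cdot b'=-1/2$, then $b+b'\in\mathfrak B$, and each element of $\mathfrak B$ arises from two ordered pairs. The kernel is $e^{2c_0}|d|^{-2}e^{1-2\cos2\theta}(1+O(|d|^2))$, where $\theta$ is the angle between $\mathsf n$ and $b+b'$. The contribution is $2\pi eI_0e^{2c_0}y^2\log\frac1\varepsilon\int W(\psi)$.

Since $\log\frac1\varepsilon=N\lambda$, we conclude that

$$\mathfrak b(Q,y)=\lambda\big(e^{4c_0}y^2Q_*,\ \ 2\beta\sigma(Q)y+2\pi eI_0e^{2c_0}y^2\big). \tag{3.13}$$

*Step 4: linear change of variables.* Put $p:=Q-\sigma(Q)Q_*/\sigma(Q_*)\in\ker\sigma$, and define $U,V$ by (3.11). By (3.13), the quadratic increments of $p$, $2\lambda\beta\sigma$ and $S$ are

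$$0,\qquad\frac{6(2I_0-I_1)}{I_0^2D^2}S^2,\qquad S\Big(2\lambda\beta\sigma+\frac SD\Big).$$

By (1.3) we have $1/D=1-2\nu$ and $\nu(1-\nu)=(D^2-1)/4D^2$. The last two increments are therefore $\nu(1-\nu)S^2$ and $S((1-\nu)U-\nu V)$. This is equivalent to (3.9). □

# 4 Solution near the melting line

The differential equation associated with (3.9) is $\dot U=(1-\nu)SU$, $\dot V=-\nu SV$. It conserves $|U|^\nu V^{1-\nu}$, and its critical solutions lie on $U=0$. We show that the full map behaves in the same way. All coordinates in this section are real, and $z$ is small.

Let $u_0(Q,z)$ be the coordinates of $F^{\rm in}(Q,y)$, with $y$ as in (3.3), and let $(u_j)_j$ be its orbit. Define

$$\tau_0:=2\pi eI_0\lambda Dz,\qquad \tau_j:=(\tau_0^{-1}+\nu j)^{-1}.$$

The map $u_0$ is analytic. Up to terms of second order in $(Q,z)$, its $Q$-coordinate is $Q$, while $S_0=\tau_0$ and $r_0=0$.

Suppose that $|s|\lesssim z$, $\|r_N\|\lesssim|u_N|^2$ and $|u_N|\gtrsim\tau_N$. Then $|s|R^{-2}\lesssim\tau_N\lesssim|u_N|$, and (3.5), (3.7) and (3.11) give

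$$K_{\rm eff}(R)=\beta+\frac\beta{2\lambda}\big((1-\nu)V_N-\nu U_N\big)+O(|u_N|^2). \tag{4.1}$$

These three conditions will hold along all the orbits below.

## 4.1 The critical orbit

**Proposition 4.1.** *There is $Q_c=O(z)$ such that the orbit $u^c_j$ starting from $u_0(Q_c,z)$ satisfies*

$$|U_j^c|+|p^c_j|+\|r_j^c\|\lesssim\tau_j^2,\qquad V_j^c=\tau_j(1+O(z^{1/2})),\qquad \lim_{j\to\infty}V_j^c/\tau_j=1 .$$

**Proof.** By the inverse function theorem, we may parametrise the initial points by $(U_0,p_0,z)$ in place of $(Q,z)$. Let $\mathcal C$ be the set of sequences $(U_j,p_j)_{j\ge0}$ with $|U_j|+|p_j|\le\tau_j^{3/2}$. It is convex and compact in the product topology.

Given such a sequence, its first entry determines $V_0=\tau_0+O(\tau_0^{3/2})$ and $r_0=O(\tau_0^2)$. Define $(V_j,r_j)$ by solving the corresponding two equations of (3.9) forward. If $\tau_j/2\le V_j\le2\tau_j$ and $\|r_j\|\le C_1\tau_j^2$, then $E(u_j)=O(\tau_j^3)$, and

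$$\frac1{V_{j+1}}-\frac1{V_j}=\nu+O(\tau_j^{1/2}),\qquad\|r_{j+1}\|\le\tfrac12C_1\tau_j^2+O(\tau_j^3)\le C_1\tau_{j+1}^2 .$$

By induction these bounds hold for all $j$. They give the assertions about $V_j$ and $r_j$, and also $S_j>0$.

Now solve the other two equations backward:

$$\hat U_j:=-\sum_{i\ge j}E_U(u_i)\prod_{l=j}^i\big(1+(1-\nu)S_l\big)^{-1},\qquad \hat p_j:=-\sum_{i\ge j}E_p(u_i).$$

Both are $O(\sum_{i\ge j}\tau_i^3)=O(\tau_j^2)$. For small $z$ this defines a map $\mathcal C\to\mathcal C$. It is continuous because the series converge uniformly. The Schauder–Tychonoff theorem gives a fixed point, which is an orbit with the required properties. □

We define $K_c(z):=\beta/(1+\beta\sigma(Q_c))$. Since $U_0^c=O(z^2)$, formula (3.11) gives $2\lambda\beta\sigma(Q_c)=-(1-\nu)\tau_0+O(z^2)$. As $(1-\nu)D=(1+D)/2$, this proves (1.4).

## 4.2 Departure from the critical orbit

Let $K=K_c+t$ with $0<|t|\le c_*z$. We represent this gas by

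$$Q(A)=Q_c(A)+\tfrac12\big(K^{-1}-K_c^{-1}\big)|A|^2,$$

and write $\bar u_j:=u_j-u_j^c$. Differentiating $u_0(Q,z)$ in $\sigma$ gives

$$\bar U_0=-\frac{2\lambda}\beta\,t\,(1+O(z)),\qquad|\bar V_0|,|\bar p_0|\le C_0|\bar U_0|,\qquad\|\bar r_0\|\le C_0\tau_0|\bar U_0|$$

for a constant $C_0\ge1$. Fix $c_*$ so small that $\tau_0/2\le V_0\le2\tau_0$ and $|U_0|\le V_0/4$. Let $n$ be the first index with $|U_n|>V_n/2$.

**Proposition 4.2.** *The index $n$ is finite, and $n\to\infty$ as $t\to0$. For $j\le n$,*

$$\tau_j/3\le V_j\le3\tau_j,\qquad|u_j|\lesssim\tau_j,\qquad\|r_j\|\lesssim\tau_j^2 .$$

*Moreover $U_n/V_n=-\frac12\operatorname{sign}t+O(\tau_n)$. There is $a=a(z,v)\in(0,\infty)$ such that, with $J_*:=a|t|^\nu$,*

$$|\bar U_j|^\nu V_j^{1-\nu}\sim J_*\qquad\text{as }t\to0\text{ and }j\to\infty\text{ with }j\le n. \tag{4.2}$$

**Proof.** We prove by induction on $j\le n$ that $\tau_j/3\le V_j\le3\tau_j$ and

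$$|\bar V_j|,|\bar p_j|\le C_0|\bar U_j|,\qquad\|\bar r_j\|\le C_0\tau_j|\bar U_j|. \tag{4.3}$$

Assume this for some $j<n$. Then $V_j/2\le S_j\le3V_j/2$, $|u_j|\lesssim\tau_j$ and $\|r_j\|\lesssim\tau_j^2$. By (3.10),

$$E(u_j)=O(\tau_j^3),\qquad E(u_j)-E(u_j^c)=O(\tau_j^2|\bar U_j|).$$

Using $U_j^c=O(\tau_j^2)$, we obtain from (3.9)

$$\bar U_{j+1}=\bar U_j\big(1+(1-\nu)S_j+O(\tau_j^2)\big),\qquad V_{j+1}=V_j\big(1-\nu S_j+O(\tau_j^2)\big), \tag{4.4}$$

$$\bar V_{j+1}=(1-\nu S_j-\nu V_j^c)\bar V_j-\nu V_j^c\bar U_j+O(\tau_j^2|\bar U_j|).$$

It follows that $1/V_{j+1}-1/V_j\in[\nu/3,3\nu]$ and $|\bar U_{j+1}|\ge(1+c\tau_j)|\bar U_j|$. We also get

$$|\bar V_{j+1}|,|\bar p_{j+1}|\le(C_0+C\tau_j^2)|\bar U_j|,\qquad\|\bar r_{j+1}\|\le\big(\tfrac12C_0\tau_j+C\tau_j^2\big)|\bar U_j| .$$

For small $z$ this closes the induction.

Before time $n$, the sequence $\bar U_j$ keeps its sign and increases in modulus, while $|\bar U_j|\lesssim\tau_j$. So $n$ is finite. The ratio $U_j/V_j$ changes by $O(\tau_j)$ in one step, which gives the claim about $U_n/V_n$. Continuity of each $u_j$ in $t$ gives $n\to\infty$.

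Put $J_j:=|\bar U_j|^\nu V_j^{1-\nu}$. The terms linear in $S_j$ in (4.4) cancel in $\log(J_{j+1}/J_j)$. Hence

$$|\log(J_j/J_i)|\lesssim\sum_{l\ge i}\tau_l^2\lesssim\tau_i,\qquad i\le j\le n. \tag{4.5}$$

For fixed $i$, the function $t\mapsto\bar U_i$ is differentiable at zero. Its derivative is non-zero, because $|\bar U_i|\ge|\bar U_0|$. So $J_i/|t|^\nu$ converges to the same limit $a_i\in(0,\infty)$ as $t\to0$ from either side. By (4.5), the sequence $\log a_i$ is Cauchy, and (4.2) holds with $a:=\lim_ia_i$. □

Since $\nu<1/2$, formula (4.1) shows that

$$K_{\rm eff}(R)>\beta\qquad\text{for }N\le n. \tag{4.6}$$

## 4.3 The solid side

**Proposition 4.3.** *Let $t>0$. Then $K_{\rm eff}(R)>\beta$ for all $R$, and the orbit converges to a fixed point $F_*(Q_\infty)$ with $\sigma(Q_\infty)<0$. As $t\downarrow0$, we have $-2\lambda\beta\sigma(Q_\infty)\sim J_*$.*

**Proof.** Put $m:=V_n$, so that $S_n=m/2+O(m^2)$. We claim that, for a suitable constant $C_1$ and all $j\ge n$,

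$$m/2\le-U_j<V_j\le m,\qquad|p_j-p_n|\le m,\qquad\|r_j\|\le C_1mS_j. \tag{4.7}$$

This holds at $j=n$. If it holds up to $j$, then $S_j>0$, and $|E(u_j)|\lesssim m^2S_j$ by (3.10). Therefore

$$U_{j+1}-U_j=S_j\big((1-\nu)U_j+O(m^2)\big),\qquad V_{j+1}-V_j=S_j\big(-\nu V_j+O(m^2)\big).$$

Both increments are negative, and $1-2m\le S_{j+1}/S_j\le1-m/4$. In particular $\sum_{i=n}^jS_i\le2$, so $|p_{j+1}-p_n|\lesssim m^2$. Finally,

$$\|r_{j+1}\|\le\big(\tfrac12C_1m+Cm^2\big)S_j\le C_1mS_{j+1}.$$

This proves (4.7). Together with (4.1) and (4.6), it gives $K_{\rm eff}(R)>\beta$.

All increments are summable, and $S_j\to0$, $r_j\to0$. So the orbit converges to some $F_*(Q_\infty)$. By (3.11), $-2\lambda\beta\sigma(Q_\infty)=V_\infty=-U_\infty\ge m/2$.

The increment of $\log(|U_j|^\nu V_j^{1-\nu})$ is $O(mS_j)$. Hence $V_\infty=|U_n|^\nu V_n^{1-\nu}(1+O(m))$. As $t\downarrow0$ we have $m\to0$ and $U_n\sim\bar U_n$, so (4.2) gives $V_\infty\sim J_*$. □

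## 4.4 The unbinding length

**Proposition 4.4.** *There is $\delta_0>0$ such that $\xi_\delta<\infty$ for $t<0$ and $0<\delta\le\delta_0$. As $t\uparrow0$,*

$$\log\xi_\delta\sim\frac{\lambda\pi}{J_*\sin(\pi\nu)} .$$

**Proof.** Let $\varepsilon_0>0$ be a small constant, take $z\ll\varepsilon_0$, and let $n'$ be the first index with $U_{n'}>\varepsilon_0$. We claim that, for a suitable $C_1$ and $n\le j\le n'$,

$$-U_j/2\le V_j\le2U_j,\qquad|p_j|\le C_1U_j,\qquad\|r_j\|\le C_1U_j^2. \tag{4.8}$$

This holds at $j=n$. If it holds at $j<n'$, then $E(u_j)=O(U_j^3)$, so

$$\tfrac14U_j^2\le U_{j+1}-U_j\le2U_j^2,\qquad V_{j+1}=(1-\nu S_j)V_j+O(U_j^3).$$

The increase of $U_j$ absorbs the cubic errors in $V$ and $p$, and the contraction of $\mathcal L$ absorbs the error in $r$. So (4.8) holds at $j+1$. It also follows that

$$n'-j\lesssim1/U_j,\qquad|V_j|\le V_n+CU_j^2,\qquad n\le j\le n'. \tag{4.9}$$

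At $N=n'$, formulas (4.1) and (4.9) give $K_{\rm eff}(R)\le\beta-\delta_0$ with $\delta_0:=c\varepsilon_0$. Thus $\xi_\delta<\infty$. Conversely, suppose $K_{\rm eff}(R)\le\beta-\delta$ and $N\le n'$. Then $N>n$ by (4.6), and $U_N\gtrsim\delta$ by (4.1). By (4.9), therefore,

$$\log\xi_\delta=\lambda n'+O(1/\delta). \tag{4.10}$$

It remains to find the asymptotics of $n'$. Fix $\varepsilon\in(0,1/4)$ and put $\omega_j:=U_j/V_j$. Let $j_1$ be the first index with $\bar U_j\ge\varepsilon V_j$. As $t\uparrow0$ we have $j_1\to\infty$, $j_1\le n$ and $\omega_{j_1}\to\varepsilon$. By (4.2), $V_{j_1}\sim\varepsilon^{-\nu}J_*$. Since $V_{j_1}\le3\tau_{j_1}$, this implies $j_1\lesssim\varepsilon^\nu/J_*$.

Let $j_2$ be the first index after $j_1$ with $\omega_j\ge1/\varepsilon$. For $j_1\le j<j_2$, Proposition 4.2 and (4.8) give

$$U_{j+1}=U_j\big(1+(1-\nu)S_j+O_\varepsilon(S_j^2)\big),\qquad V_{j+1}=V_j\big(1-\nu S_j+O_\varepsilon(S_j^2)\big).$$

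For small $|t|$, the sequence $V_j$ decreases in this range. Hence $S_j=O_\varepsilon(J_*)$ there, and $j_2<n'$. We have

$$\log(\omega_{j+1}/\omega_j)=S_j+O_\varepsilon(S_j^2), \tag{4.11}$$

so $\sum_jS_j=O_\varepsilon(1)$ and $\sum_jS_j^2\to0$ over this range. It follows that $U_j^\nu V_j^{1-\nu}\sim J_*$ uniformly, that is,

$$S_j\sim J_*\,\omega_j^{-\nu}(1+\omega_j).$$

Divide (4.11) by $S_j$ and sum over $j$. The result is a Riemann sum, and

$$J_*(j_2-j_1)\to\int_\varepsilon^{1/\varepsilon}\frac{\omega^{\nu-1}}{1+\omega}\,\mathrm d\omega .$$

Finally, $U_{j_2}\sim\varepsilon^{\nu-1}J_*$, so (4.9) gives $n'-j_2\lesssim\varepsilon^{1-\nu}/J_*$. Letting first $t\uparrow0$ and then $\varepsilon\downarrow0$, we obtain

$$J_*n'\to\int_0^\infty\frac{\omega^{\nu-1}}{1+\omega}\,\mathrm d\omega=\frac\pi{\sin(\pi\nu)} .$$

With (4.10), this proves the claim. □

**Proof of Theorem 1.1.** The expansion (1.4) was proved in Section 4.1. At $K=K_c$ the orbit converges to $0=F_*(0)$, and $K_{\rm eff}(R)>\beta$ by (4.1). Part 1 then follows from Proposition 4.3 and Corollary 3.5. Part 2 is contained in Proposition 4.4.

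To prove continuity, let $z_i\to z>0$ and let $Q'$ be a limit point of $Q_c(z_i)$. The orbit starting from $u_0(Q',z)$ satisfies $|u_j|\lesssim\tau_j$. So $K':=\beta/(1+\beta\sigma(Q'))$ has $K_{\rm ren}=\beta$. By (1.4), $K'=K_c(z)+O(z^2)$, which lies in the range covered by Sections 4.2–4.4. By continuity, $K_{\rm eff}(R)\ge\beta$ at $(K',z)$ for every $R$. Parts 1 and 2 now force $K'=K_c(z)$. □

**Proof of Theorem 1.2.** Put $\mathfrak a:=8\pi a/\lambda$. By Corollary 3.5 and Proposition 4.3,

$$K_{\rm ren}-\beta\sim\frac{\beta J_*}{2\lambda}=\mathfrak a\,t^\nu,$$

which is (1.5). Proposition 4.4 gives (1.6). On the critical orbit, $V_N^c\sim1/(\nu N)$, $U_N^c=O(N^{-2})$ and $\lambda N\sim\log R$. Inserting these into (4.1) gives (1.7). □

# Appendix A Proof of Lemma 2.5

We may assume that $\|F\|_\Lambda\le1$ and that $\ell=L^n$ is large. Let $\zeta$ have covariance $\Gamma:=\Gamma_{1,\ell}$, and let $x_B$ be the centre of a block $B$.

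**Charge sectors.** For $b\in\mathbb L$, let $F_b(B,\varphi)$ be the average of $e^{-ib\cdot\mathsf c}F(B,\varphi+\mathsf c)$ over $\mathsf c\in\mathbb R^2/\mathbb L^*$. Then $\|F_b(B)\|_B\le1$. By holomorphy, the series $F=\sum_bF_b$ converges absolutely. We have

$$F_b(B,\varphi+\mathsf c)=e^{ib\cdot\mathsf c}F_b(B,\varphi) \tag{A.1}$$

for real constants $\mathsf c$. The identity extends to complex $\mathsf c$ whenever both fields lie in the domain, since the admissible $\mathsf c$ form a convex tube.

Put $H_b(f):=\mathbb EF_b(B,f+\zeta)$. We claim that, for real $f_1$ and $\|f_2\|_{C^2(B^+)}<\mathfrak h/2$,

$$|H_b(f_1+f_2)|\le2\epsilon_b\,e^{2\kappa\mathcal R_B(f_1)},\qquad\epsilon_0:=1,\quad\epsilon_b:=\ell^{2-4|b|}\ \ (b\ne0). \tag{A.2}$$

For $b=0$ this follows from Part 2 of Lemma 2.2. For $b\ne0$, put $\mathsf e=b/|b|$ and $\gamma_0=4\log\ell$. For real $t$, the Cameron–Martin formula and (A.1) give

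$$H_b(f)=e^{-t^2\gamma_0/2+it|b|\gamma_0}\,\mathbb E\Big[e^{-t\,\mathsf e\cdot\zeta(x_B)}F_b\big(B,f+\zeta+t(\Gamma(\cdot-x_B)-\Gamma(0))\mathsf e\big)\Big].$$

By (2.2), the right-hand side is holomorphic in $|t|<2$. We may therefore take $t=i$, where the prefactor equals $\ell^{2-4|b|}$. This proves (A.2).

**Taylor expansion.** Let $\psi=\psi_1+\psi_2$, with $\psi_1$ real and $\|\psi_2\|_{C^2(B'^+)}<\mathfrak h$. Put

$$\Theta:=1+\mathcal R_{B'}(\psi_1)^{1/2},\qquad\mathcal G:=e^{\kappa\mathcal R_{B'}(\psi_1)/2}.$$

Sobolev's inequality gives $|\nabla\psi|+|\nabla^2\psi|\lesssim\Theta$ on $B'^+$. For $B\subset\ell B'$, define $f:=\psi(\cdot/\ell)-\psi(x_B/\ell)$ on $B^*$, and split it as $f=f_1+f_2$ accordingly. Then

$$\|f_2\|_{C^2(B^+)}\le\mathfrak h/\ell,\qquad\|f\|_{C^2(B^+)}\lesssim\Theta/\ell,\qquad\mathcal R_B(f_1)\lesssim\ell^{-2}\mathcal R_{B'}(\psi_1).$$

For the last bound, use Sobolev's inequality on the first derivatives and scaling on the higher ones. In particular $e^{2\kappa\mathcal R_B(f_1)}\le\mathcal G$ for large $\ell$. By (A.1),

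$$\mathbb EF(B,\psi(\cdot/\ell)+\zeta)=\sum_{b\in\mathbb L}e^{ib\cdot\psi(x_B/\ell)}H_b(f). \tag{A.3}$$

Let $T_{j-1}H_b$ be the Taylor polynomial of $H_b$ at zero of degree $j-1$. For $j\le3$,

$$|H_b(f)-T_{j-1}H_b(f)|\lesssim\epsilon_b(\Theta/\ell)^j\mathcal G. \tag{A.4}$$

If $\|f\|_{C^2}\le\mathfrak h/4$, this is Cauchy's estimate based on (A.2) with $f_1=0$. Otherwise $\Theta/\ell\gtrsim1$, and we bound $H_b(f)$ and the Taylor terms separately.

We now treat the terms of (A.3).

- If $|b|>1$, then $|b|\ge\sqrt3$. These terms sum to at most $2\mathcal G\sum_{|b|\ge\sqrt3}e^{\mathfrak h|b|}\ell^{2-4|b|}\lesssim\ell^{-3}\mathcal G$.

- If $|b|=1$, then $H_b(f)=H_b(0)+O(\ell^{-3}\Theta\mathcal G)$. The symmetries of Definition 2.1 act transitively on the pairs $(B,b)$. Hence $H_b(0)=y_n\operatorname{area}(B/\ell)$, where $y_n=O(1)$ depends neither on $B$ nor on $b$.

- The function $H_0$ is even. Also $f=\ell^{-1}A(\cdot-x_B)+O(\Theta\ell^{-2})$ in $C^2(B^+)$, where $A=\nabla\psi(x_B/\ell)$. By (A.4) with $j=3$,
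$$H_0(f)=H_0(0)-\operatorname{area}(B/\ell)\,Q_n(A)+O(\ell^{-3}\Theta^3\mathcal G)$$
for a quadratic form $Q_n=O(1)$. Translations and point reflections act transitively on blocks and trivially on $A$, so $Q_n$ does not depend on $B$. It is invariant under the stabiliser of $B$, which together with $-\mathbb 1$ generates $D_6$. Hence $Q_n\in\mathcal Q$.

Replacing the values at $x_B/\ell$ by averages over $B/\ell$ costs $O(\ell^{-3}\Theta^2)$ per block. Sum over the $\ell^2$ blocks in (2.7) and subtract the value at $\psi=0$. This gives

$$\big|(\mathcal L^nF)(B',\psi)-\mathcal V(Q_n,y_n)(B',\psi)\big|\lesssim\ell^{-1}\Theta^3\mathcal G\lesssim\ell^{-1}e^{\kappa\mathcal R_{B'}(\psi_1)},$$

which is the assertion of the lemma. □
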